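\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bU}{\mathbb U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
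\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tup}[1]{\mathbf{#1}}
\newcommand{\Ws}{\mathrm{W}^*}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}

\title[Free independence of Pinsker algebras]{Free independence of Pinsker algebras\\ and the structure of random embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cM\cong L(F_r)$ be the subalgebra of a matrix ultraproduct $\cQ$ generated by independent Haar random unitaries. Jekel and Kunnawalkam Elayavalli proved that the Pinsker algebras of the generators are freely independent. We treat all Pinsker algebras of $\cQ$ that meet $\cM$ diffusely. Each of them is free from $\cM$ with amalgamation over the intersection, and a family of them is free exactly when the intersections are. In particular, the approximate commutants of any two non-commuting words in Haar random unitaries are asymptotically free. The same structure theorem holds in ultrapowers of every Connes-embeddable tracial von Neumann algebra, with no free product hypothesis. The main ingredient is that Pinsker algebras are mixing of all orders. We also settle two conjectures of Hayes, Jekel, and Kunnawalkam Elayavalli: almost surely, the inclusion $\cM\subseteq\cQ$ is weakly coarse, but it is not existential.
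\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Fix $2\le r\le\infty$, and let $\tup U^{(n)}=(U_j^{(n)})_j$ be an $r$-tuple of independent $n\times n$ Haar random unitaries. By Voiculescu's theorem \cite{Voi91,Voi98}, these matrices behave for large $n$ like the generators of the free group $F_r$. Jekel and Kunnawalkam Elayavalli \cite{JKE} showed that asymptotic freeness is inherited by any matrices that approximately commute with the respective $U_j^{(n)}$, even if they are chosen after seeing all the unitaries. Their proof uses the independence of the eigenbases of the $U_j^{(n)}$, so it does not apply to a pair such as $U_1$ and $U_1U_2U_1^*U_2^*$. Our first result determines the words for which the phenomenon occurs.

\begin{introthm}[Approximate commutants of words]\label{thm:words}
Let $w_1,\dots,w_k\in F_r\setminus\{e\}$, and let $v_j$ generate the maximal cyclic subgroup containing $w_j$. The following are equivalent.
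\begin{enumerate}
\item The elements $v_1,\dots,v_k$ are a free basis of the subgroup they generate.
\item Almost surely, any contractions $B_1^{(n)},\dots,B_k^{(n)}$ with $\norm{[w_j(\tup U^{(n)}),B_j^{(n)}]}_2\to0$ for each $j$ are asymptotically $*$-free.
\end{enumerate}
In particular, \textup{(2)} holds for any two words that do not commute.
\end{introthm}

For a free ultrafilter $\cU$ on $\bN$, put $\cQ=\prod_{n\to\cU}M_n(\bC)$ and $u_j=[U_j^{(n)}]_n$. Let $\cM\cong L(F_r)$ be the von Neumann algebra generated by the $u_j$. A \emph{Pinsker algebra} of a Connes-embeddable algebra $\cN$ is a diffuse subalgebra $\cP$ that is maximal subject to $h(\cP:\cN)=0$, where $h$ is the $1$-bounded entropy of Jung and Hayes \cite{Jung,Hay18,HJNS}. Each diffuse amenable subalgebra lies in a unique Pinsker algebra, which also contains its relative commutant. The main theorem of \cite{JKE} says that the Pinsker algebras of the $u_j$ in $\cQ$ are almost surely free.

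We extend this to all Pinsker algebras that meet $\cM$ diffusely. Call subalgebras $\cB_1,\cB_2\subseteq\cM$ \emph{disjoint} if they have no conjugate corners, that is, if no nonzero partial isometry $v\in\cM$ satisfies $v\cB_2v^*\subseteq\cB_1$ and $v^*\cB_1v\subseteq\cB_2$.

\begin{introthm}[Freeness of Pinsker algebras in matrix ultraproducts]\label{thm:main}
Almost surely, the following holds for every $\cU$. Let $(\cB_i)_{i\in I}$ be any diffuse maximal amenable subalgebras of $\cM$, and let $\cP_i$ be the Pinsker algebra of $\cB_i$ in $\cQ$.
\begin{enumerate}
\item We have $\cP_i\cap\cM=\cB_i$, and $\cP_i$ and $\cM$ are free with amalgamation over $\cB_i$.
\item If the $\cB_i$ are pairwise disjoint, then the algebras $\cM\vee\cP_i$ are free with amalgamation over $\cM$.
\item The family $(\cP_i)_{i\in I}$ is free if and only if $(\cB_i)_{i\in I}$ is free.
\end{enumerate}
Every Pinsker algebra of $\cQ$ that meets $\cM$ diffusely arises in this way.
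\end{introthm}

The theorem of \cite{JKE} is the case $\cB_i=\Ws(u_i)$ of (3). The freeness in Theorem \ref{thm:main} comes from a general property of Pinsker algebras, which needs neither random unitaries nor a free product decomposition.

\begin{introthm}[Freeness of Pinsker algebras in ultrapowers]\label{thm:ultra}
Let $\cM$ be any Connes-embeddable tracial von Neumann algebra, and let $\cV$ be a free ultrafilter on any set. Let $(\cB_i)_{i\in I}$ be Pinsker algebras of $\cM$, and let $\cP_i$ be the Pinsker algebra of $\cB_i$ in $\cM^{\cV}$. Then \textup{(1)--(3)} of Theorem \ref{thm:main} hold. They also hold with $\cB_i^{\cV}$ in place of $\cP_i$.
\end{introthm}

By the solution of the Peterson--Thom conjecture \cite{Hay22,BeCa,BoCo1}, the Pinsker algebras of $L(F_r)$ are its maximal amenable subalgebras. Hence all of these satisfy a strong form of Popa's asymptotic orthogonality property \cite{Popa}.

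\begin{introcor}[Maximal amenable subalgebras of free group factors]
Let $\cB\subseteq L(F_r)$ be maximal amenable. The algebra generated by $\cB^{\cV}$ and all the commutants $\cA'\cap L(F_r)^{\cV}$ of diffuse subalgebras $\cA\subseteq\cB$ is free from $L(F_r)$ with amalgamation over $\cB$.
\end{introcor}

Theorem \ref{thm:main} would follow from Theorem \ref{thm:ultra} if the random inclusion $\cM\subseteq\cQ$ were \emph{existential}. This means that every separable intermediate algebra embeds into an ultrapower of $\cM$ by a map extending the diagonal embedding. Hayes, Jekel, and Kunnawalkam Elayavalli conjectured that it is, with \cite{JKE} as evidence \cite[Conjecture 1.2]{HJK26}. They also made the weaker conjecture \cite[Conjecture 1.1]{HJK26} that it is \emph{weakly coarse}, meaning that
\begin{equation}\label{eq:coarse}
\Big\|\sum_j a_j\xi b_j\Big\|_2\le\Big\|\sum_j a_j\otimes b_j^{\op}\Big\|_{\min}\norm{\xi}_2\qquad(a_j,b_j\in\cM,\ \xi\in\cQ\ominus\cM).
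\end{equation}
See \cite[Theorem 1.3]{HJK26} for these formulations. We prove the weaker conjecture and disprove the stronger one. Our substitute for existentiality is \emph{algebraic closedness} (Definition \ref{def:closed}), which asks that every tuple orthogonal to $\cM$ have many orthogonal copies over $\cM$.

\begin{introthm}[Structure of the random embedding]\label{thm:embedding}
Almost surely, for every $\cU$, the inclusion $\cM\subseteq\cQ$ is
\begin{enumerate}
\item algebraically closed,
\item weakly coarse,
\item not existential.
\end{enumerate}
\end{introthm}

\subsection{Broader context and motivation}

Freeness of commutants in ultrapowers of free products was discovered by Houdayer and Ioana \cite{HI}. It was extended to larger algebras in \cite{JKE} under Connes embeddability. Ariza Mej\'ia, Chifan, Fern\'andez Quero, and Ioana \cite{ACFI} call $\cB\subseteq\cM$ an \emph{asymptotically free factor} if $\cB^{\cV}$ and $\cM$ are free over $\cB$. They prove this for $L(H)\subseteq L(G)$ when $H$ is hyperbolically embedded in $G$. Theorem \ref{thm:ultra} gives the same property for every Pinsker algebra. Shlyakhtenko \cite{Shl} recently showed that the radial masa and the masas of maximal cyclic subgroups are freely complemented in free group factors. For those masas, part (1) of Theorem \ref{thm:ultra} also follows from his work and \cite{JKE}. We do not remove Connes embeddability from the free product results of \cite{JKE}, and Remark \ref{rem:amalgam} shows that their direct analogue with amalgamation is false.

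Our starting point is that Pinsker algebras are mixing of all orders (Theorem \ref{thm:mixing}). This parallels the theorem of Rokhlin and Sinai \cite{RS} on systems of completely positive entropy. Ordinary mixing follows from Hayes' coarseness theorem \cite[Theorem 3.8]{Hay18}. For higher orders, we show that an element has zero entropy if it can be recovered after adding arbitrarily strong Gaussian noise. The measure shift used there comes from the proof of the dual Sudakov inequality \cite[\S3.3]{LT} and its multilinear version due to Lata{\l}a \cite{Lat}.

For Theorem \ref{thm:embedding}(1), we combine Hermite expansions with classical invariant theory. Part (2) then needs only a bound on the \emph{number} of outlying eigenvalues of a tensor model. We obtain this by the polynomial method of Chen, Garza-Vargas, Tropp, and van Handel \cite{CGTV,CGV}. For part (3), we build a spin glass on the unitary group and apply the overlap gap method of Gamarnik--Sudan \cite{GS} and Rahman--Vir\'ag \cite{RV}; see also \cite{GJW}.

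\subsection{Notation and organization}

Von Neumann algebras carry a faithful normal tracial state $\tau$, subalgebras are unital, and embeddings preserve the trace. The normalized trace on $M_n(\bC)$ is $\tr_n$, and $\bU_n$ is the unitary group. We put $\ip{x,y}=\tau(y^*x)$, summed over coordinates in the case of tuples, and $\norm{\cdot}_2$ is the associated norm. We write $\cN\ominus\cM$ for the kernel of the conditional expectation $E_{\cM}$. The \emph{law} of a tuple is its family of $*$-moments, with the topology of pointwise convergence. GUE and Ginibre matrices have entries of variance $1/n$. No assumption is made on the joint distribution of matrices of different sizes.

We prove the mixing theorem in \S\ref{sec:mixing} and deduce Theorem \ref{thm:ultra} in \S\ref{sec:general}. In \S\ref{sec:matrix} we prove Theorem \ref{thm:embedding}(1)--(2) and then Theorems \ref{thm:main} and \ref{thm:words}. Theorem \ref{thm:embedding}(3) is proved in \S\ref{sec:existential}.

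\section{Mixing of Pinsker algebras}\label{sec:mixing}

Throughout this section, $\cN$ is Connes embeddable. We recall what we need about entropy, give a criterion for membership in a Pinsker algebra, and deduce mixing of all orders.

\subsection{Useful facts about $1$-bounded entropy}

Let $\tup x,\tup z$ be finite tuples of contractions in $\cN$, and let $\cO$ be a neighborhood of the law of $(\tup x,\tup z)$. An \emph{$\cO$-microstate} is a tuple $(\tup X,\tup Z)$ of contractions in $M_n(\bC)$ whose law lies in $\cO$. For $\cA\subseteq\cN$, the condition $h(\cA:\cN)=0$ means the following.
\begin{quote}
For every $\tup x$ from $\cA$ and all $\epsilon,\eta>0$, there are $\tup z$ and $\cO$ such that, for large $n$, the components $\tup X$ of the $\cO$-microstates lie within $\norm{\cdot}_2$-distance $\epsilon$ of a union of at most $e^{\eta n^2}$ unitary conjugation orbits.
\end{quote}
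The condition is unchanged if $\tup x$ and $\tup z$ are restricted to given generating sets of $\cA$ and $\cN$. For this and the following facts, see \cite{Hay18} and \cite[\S2 and Appendix]{HJK25}.
\begin{enumerate}[(H1)]
\item If $\cA_1\subseteq\cA_2\subseteq\cN_2\subseteq\cN_1$, then $h(\cA_1:\cN_1)\le h(\cA_2:\cN_2)$.
\item We have $h(\cA:\cN)=h(\cA:\cN^{\cV})$ for every ultrafilter $\cV$.
\item If $\cA$ is amenable, then $h(\cA:\cN)=0$.
\item A diffuse subalgebra of entropy zero lies in a unique Pinsker algebra $\cP$. This $\cP$ contains every subalgebra of entropy zero that meets it diffusely. It also contains the relative commutant of each of its diffuse subalgebras.
\end{enumerate}

Call a Connes-embeddable extension $\widehat{\cN}\supseteq\cN$ \emph{conservative} if $h(\cA:\widehat{\cN})=0$ implies $h(\cA:\cN)=0$ for all $\cA\subseteq\cN$. In that case, each Pinsker algebra $\cP$ of $\cN$ lies in a Pinsker algebra $\widehat{\cP}$ of $\widehat{\cN}$, and $\widehat{\cP}\cap\cN=\cP$ by maximality.

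\begin{lem}[Voiculescu]\label{lem:free}
Let $\tup x$ be a finite tuple of contractions, and let $\tup c$ be a circular $k$-tuple free from it. Let $\cO_1$ be a neighborhood of the law of $(\tup x,\tup c)$. There is a neighborhood $\cO$ of the law of $\tup x$ with the following property for large $n$. If $\tup X$ is an $\cO$-microstate and $\tup C$ is a $k$-tuple of independent Ginibre matrices, then with probability at least $1/2$ the law of $(\tup X,\tup C)$ is in $\cO_1$ and $\max_j\norm{C_j}\le3$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $\tup X$ of growing size whose laws converge to that of $\tup x$. This contradicts the asymptotic freeness of Gaussian and deterministic matrices, together with $\norm{C_j}\to2$; see \cite{Voi98} or \cite[Chapter 5]{AGZ}.
\end{proof}

\begin{lem}\label{lem:conj}
There is a conservative extension of $\cN$ in which all Pinsker algebras are unitarily conjugate.
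\end{lem}

\begin{proof}
Let $c$ be a circular element. By Lemma \ref{lem:free}, all sufficiently good microstates for a tuple $(\tup x,\tup z)$ from $\cN$ extend to microstates for $(\tup x,\tup z,c/3)$ of any prescribed accuracy. Hence the $\mathrm{II}_1$ factor $\cN*\Ws(c)$ is a conservative extension. By (H2), so is its ultrapower along a free ultrafilter on $\bN$. Any two Haar unitaries in that ultrapower are conjugate. A Pinsker algebra is determined by any Haar unitary it contains, by (H4).
\end{proof}

\subsection{Vanishing entropy via Gaussian noise}

\begin{lem}[Recovery from noise]\label{lem:noise}
Let $\cP$ be a Pinsker algebra of $\cN$, and let $y,g_1,\dots,g_k\in\cN$. Let $\tup c$ be a circular $k$-tuple free from $\cN$. If $y\in\Ws(\cP,\tup g+K\tup c)$ for every $K>0$, then $y\in\cP$.
\end{lem}

\begin{proof}
We may assume that $y$ and the $g_j$ are contractions. By maximality, it suffices to show $h(\Ws(\cP,y):\cN)=0$. So we verify the covering condition for $(\tup b,y)$, where $\tup b$ is a finite tuple of contractions in $\cP$. We are free to enlarge $\tup b$.

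Fix $\epsilon,\eta>0$, and choose $K$ with $2k/K^2\le\eta$. After enlarging $\tup b$, there is a $*$-polynomial $F$ with $\norm{F(\tup b,\tup g+K\tup c)-y}_2<\epsilon$. Choose $\delta\in(0,\epsilon)$, independent of $n$, such that
\[
\norm{\tup B-\tup B_0}_2\le\delta\implies\norm{F(\tup B,\tup W)-F(\tup B_0,\tup W)}_2\le\epsilon
\]
whenever $\tup B,\tup B_0$ consist of contractions and $\max_j\norm{W_j}\le1+3K$.

By $h(\cP:\cN)=0$ and Lemma \ref{lem:free}, there are $\tup z$ and a neighborhood $\cO$ of the law of $(\tup b,y,\tup g,\tup z)$ with the following properties for large $n$.
\begin{enumerate}[(a)]
\item There is a set $\Xi$ of at most $e^{\eta n^2}$ tuples of contractions such that every $\cO$-microstate $(\tup B,Y,\tup G,\tup Z)$ can be conjugated so that $\tup B$ is within $\delta$ of $\Xi$.
\item For every $\cO$-microstate, with probability at least $1/2$ we have $\max_j\norm{C_j}\le3$ and $\norm{F(\tup B,\tup G+K\tup C)-Y}_2<\epsilon$.
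\end{enumerate}
Fix $\tup B_0\in\Xi$. For an $\cO$-microstate with $\norm{\tup B-\tup B_0}_2\le\delta$, put
\[
D_Y=\{\tup W\in M_n(\bC)^k:\norm{F(\tup B_0,\tup W)-Y}_2<2\epsilon\}.
\]
Let $\gamma$ and $\gamma_{\tup G}$ be the distributions of $K\tup C$ and $\tup G+K\tup C$. By (b), $\gamma_{\tup G}(D_Y)\ge1/2$. The density of $\gamma$ is proportional to $\exp(-n^2\norm{\tup W}_2^2/K^2)$, so Cauchy--Schwarz gives
\[
\frac14\le\gamma(D_Y)\int\Big(\frac{d\gamma_{\tup G}}{d\gamma}\Big)^2d\gamma=\gamma(D_Y)\,e^{2n^2\norm{\tup G}_2^2/K^2}\le\gamma(D_Y)\,e^{\eta n^2}.
\]
The sets $D_Y$ and $D_{Y'}$ are disjoint when $\norm{Y-Y'}_2\ge4\epsilon$. Thus a $4\epsilon$-separated family of such $Y$ has at most $4e^{\eta n^2}$ members. By (a), the components $(\tup B,Y)$ of the $\cO$-microstates lie within $5\epsilon$ of at most $4e^{2\eta n^2}$ orbits. Since $\epsilon$ and $\eta$ were arbitrary, the proof is complete.
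\end{proof}

\subsection{Proof of mixing of all orders}

Below, limits in $t$ are weak limits along a fixed ultrafilter on an index set.

\begin{lem}\label{lem:first}
Let $\cP_0,\dots,\cP_k$ be Pinsker algebras of $\cN$, not necessarily distinct, and let $g_1,\dots,g_k\in\cN$. Let $(x_j^t)_t$ be a bounded family in $\cP_j$, and put $w_j^t=x_0^tg_1x_1^t\cdots g_jx_j^t$. Suppose that $\lim_tw_j^t=0$ for $0\le j<k$, and let $y=\lim_tw_k^t$. Then
\[
y\cP_ky^*\subseteq\cP_0\quad\text{and}\quad y^*\cP_0y\subseteq\cP_k.
\]
If $\cP_0=\cP_k$, then $y\in\cP_0$.
\end{lem}

\begin{proof}
Suppose first that all the $\cP_j$ equal $\cP$. Let $\tup c$ be a circular $k$-tuple free from $\cN$, fix $K>0$, and expand
\begin{equation}\label{eq:noisy}
x_0^t(g_1+Kc_1)x_1^t\cdots(g_k+Kc_k)x_k^t
\end{equation}
according to the first circular element that appears. The result is $w_k^t+K\sum_{j=1}^kw_{j-1}^tc_jb_j^t$, where $(b_j^t)_t$ is bounded in $\cN_j=\Ws(\cN,c_i:i\ne j)$. By freeness, $a\otimes b\mapsto ac_jb$ extends to an isometry on $L^2(\cN_j)\otimes L^2(\cN_j)$. Since $w_{j-1}^t\otimes b_j^t\to0$ weakly, \eqref{eq:noisy} converges weakly to $y$. Thus $y\in\Ws(\cP,\tup g+K\tup c)$, and Lemma \ref{lem:noise} gives $y\in\cP$.

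In general, pass to the extension $\widehat{\cN}$ of Lemma \ref{lem:conj}. Choose unitaries with $v_j\widehat{\cP}_jv_j^*=\widehat{\cP}_0$, taking $v_j=1$ when $\cP_j=\cP_0$. Replacing $x_j^t$ by $v_jx_j^tv_j^*$ and $g_j$ by $v_{j-1}g_jv_j^*$ replaces $w_j^t$ by $w_j^tv_j^*$. The first case gives $yv_k^*\in\widehat{\cP}_0$. This proves the conclusions for the algebras $\widehat{\cP}_j$, and we intersect with $\cN$.
\end{proof}

Given subalgebras $(\cB_i)_{i\in I}$ of an algebra $\cM$, define $\cI_{ii}=\cB_i$ and
\[
\cI_{ij}=\{y\in\cM:y\cB_jy^*\subseteq\cB_i,\ y^*\cB_iy\subseteq\cB_j\}\qquad(i\ne j).
\]
Note that $\cI_{ij}^*=\cI_{ji}$. Given indices $i_0,\dots,i_k$, we call $g_1,\dots,g_k\in\cM$ \emph{admissible} if $g_j$ is orthogonal to $\cI_{i_{j-1}i_j}$ for each $j$.

\begin{thm}[Mixing of all orders]\label{thm:mixing}
Let $\cM\subseteq\cN$, let $(\cP_i)_{i\in I}$ be Pinsker algebras of $\cN$, and put $\cB_i=\cP_i\cap\cM$. For $0\le j\le k$, let $(x_j^t)_t$ be a bounded family in $\cP_{i_j}$ with $\lim_tx_j^t=0$. Assume that every product of the $x_j^t$ and fixed elements of $\cM$ has its limit in $\cM$; this is automatic if $\cM=\cN$. Then for all admissible $g_1,\dots,g_k$,
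\[
\lim_t x_0^tg_1x_1^t\cdots g_kx_k^t=0.
\]
\end{thm}

\begin{proof}
We use induction on $k$, the case $k=0$ being a hypothesis. Let $k\ge1$, and let $w\in\cM$ be the limit in question. Put
\[
y=\lim_t x_1^tg_2x_2^t\cdots g_kx_k^t\,w^*x_0^t\in\cM.
\]
By induction, $x_1^tg_2\cdots g_jx_j^t\to0$ for $1\le j\le k$. Lemma \ref{lem:first} therefore shows that $y\in\cI_{i_1i_0}$. By traciality and admissibility, $\tau(w^*w)=\tau(g_1y)=\ip{g_1,y^*}=0$.
\end{proof}

\section{General freeness results}\label{sec:general}

To pass from mixing to freeness, we replace a given element by a weakly null sequence of copies of it. We first describe the inclusions for which this is possible.

\subsection{Algebraically closed inclusions}

The following name is borrowed from model theory, where an element is algebraic if its conjugates form a compact set. We only use the stated definition.

\begin{defn}\label{def:closed}
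An inclusion $\cM\subseteq\cN$ is \emph{algebraically closed} if the following holds. Let $\tup a$ and $\tup x$ be finite tuples of contractions in $\cM$ and $\cN\ominus\cM$ respectively. Let $\cO$ be a neighborhood of the law of $(\tup a,\tup x)$, and let $L\in\bN$ and $\epsilon>0$. Then there are tuples of contractions $\tup x^1,\dots,\tup x^L$ in $\cN$ such that each $(\tup a,\tup x^l)$ has law in $\cO$, and $|\ip{x_j^l,x_{j'}^{l'}}|<\epsilon$ for all $j,j'$ and all $l\ne l'$.
\end{defn}

\begin{prop}\label{prop:closed}
Let $\cM\subseteq\cN$ be algebraically closed, with $\cN$ Connes embeddable. Let $(\cP_i)_{i\in I}$ be Pinsker algebras of $\cN$ such that each $\cB_i=\cP_i\cap\cM$ is diffuse. Then
\begin{equation}\label{eq:tree}
E_{\cM}(\cP_i)=\cB_i\quad\text{and}\quad E_{\cM}(x_0g_1x_1\cdots g_kx_k)=0
\end{equation}
whenever $x_j\in\cP_{i_j}\ominus\cB_{i_j}$ and $g_1,\dots,g_k$ are admissible.
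\end{prop}

\begin{proof}
The data $(\tup a,\tup x,\cO,L,\epsilon)$ of Definition \ref{def:closed} form a directed set. Let $\widehat{\cN}$ be the ultrapower of $\cN$ along an ultrafilter containing its tails. Choosing copies for each datum gives an element $x^l\in\widehat{\cN}$ for every contraction $x\in\cN\ominus\cM$ and every $l\in\bN$. For fixed $l$, these elements have the same joint law with $\cM$ as the original ones. We thus obtain embeddings $\theta_l:\cN\to\widehat{\cN}$ that fix $\cM$ pointwise, with the spaces $\theta_l(\cN\ominus\cM)$ mutually orthogonal. In particular,
\[
\theta_l(z)\to E_{\cM}(z)\text{ weakly as }l\to\infty,\qquad z\in\cN.
\]

Let $\widehat{\cP}_i$ be the Pinsker algebra of $\cP_i$ in $\widehat{\cN}$. By (H2), $\widehat{\cP}_i\cap\cM=\cB_i$. By (H1),
\[
h(\theta_l(\cP_i):\widehat{\cN})\le h(\theta_l(\cP_i):\theta_l(\cN))=0.
\]
Since $\theta_l(\cP_i)$ contains $\cB_i$, (H4) gives $\theta_l(\cP_i)\subseteq\widehat{\cP}_i$. Letting $l\to\infty$, we get $E_{\cM}(\cP_i)\subseteq\widehat{\cP}_i\cap\cM=\cB_i$, which proves the first identity. It follows that $E_{\cM}(x_j)=0$. The second identity is now Theorem \ref{thm:mixing}, applied in $\widehat{\cN}$ to the families $(\theta_l(x_j))_l$.
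\end{proof}

\begin{lem}\label{lem:freeness}
Let $\cB_i\subseteq\cM$ be diffuse, and let $\cP_i\supseteq\cB_i$ be subalgebras of some $\cN\supseteq\cM$ that satisfy \eqref{eq:tree}. Then \textup{(1)--(3)} of Theorem \ref{thm:main} hold.
\end{lem}

\begin{proof}
Statement (1) is the case of \eqref{eq:tree} in which all indices are equal.

Let $i\ne j$, and let $y=v|y|$ be the polar decomposition of some $y\in\cI_{ij}$. Then $|y|\in\cB_j$. Since $v$ is the $\norm{\cdot}_2$-limit of $y(|y|+\epsilon)^{-1}$ as $\epsilon\to0$, we also have $v\in\cI_{ij}$. Hence $\cI_{ij}=\{0\}$ if $\cB_i$ and $\cB_j$ are disjoint.

For (2), Kaplansky's theorem and (1) allow us to approximate each element of $(\cM\vee\cP_i)\ominus\cM$, boundedly and in $\norm{\cdot}_2$, by linear combinations of words
\[
gx_0g_1\cdots g_kx_kg',\qquad g,g'\in\cM,\quad g_j\in\cM\ominus\cB_i,\quad x_j\in\cP_i\ominus\cB_i.
\]
In an alternating product of such words, all inner coefficients are admissible. So \eqref{eq:tree} gives (2).

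In (3), one implication is trivial. Assume that the $\cB_i$ are free. Consider an alternating product of trace-zero elements of the $\cP_i$. Split each factor into a trace-zero element of $\cB_i$ and an element of $\cP_i\ominus\cB_i$, and expand. The term involving only the $\cB_i$ has trace zero. By \eqref{eq:tree}, it remains to show that the inner coefficients in the other terms are admissible.

Let $g$ be the coefficient between consecutive letters from $\cP_i\ominus\cB_i$ and $\cP_j\ominus\cB_j$. Either $g=1$ and $i\ne j$, or $g$ is a nonempty reduced word in the free family whose first index is not $i$ and whose last index is not $j$. If $i=j$, then $g\perp\cB_i$ by freeness. If $i\ne j$, then freeness gives
\[
\tau(g^*agb)=\tau(a)\tau(b)\norm{g}_2^2\qquad(a\in\cB_i,\ b\in\cB_j).
\]
So $a\otimes b\mapsto agb$ is bounded on $L^2(\cB_i)\otimes L^2(\cB_j)$. Let $y=v|y|\in\cI_{ij}$ be nonzero. Choose weakly null unitaries $w_n$ in the diffuse corner $v^*v\cB_jv^*v$, and put $w_n'=vw_nv^*\in\cB_i$. Then $w_n'\to0$ weakly and $v=w_n'vw_n^*$, so
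\[
\ip{g,y}=\ip{g|y|,v}=\ip{w_n'^*\,g\,|y|w_n,v}\to0.
\]
Thus $g\perp\cI_{ij}$.
\end{proof}

\subsection{Free independence phenomena in ultrapowers}

\begin{proof}[Proof of Theorem \ref{thm:ultra}]
For $x=[x^t]_t\in\cM^{\cV}$, the expectation $E_{\cM}(x)$ is the weak limit of $x^t$ along $\cV$. Represent a tuple $\tup x$ as in Definition \ref{def:closed} by tuples of contractions $\tup x^t$ in $\cM$. Then the law of $(\tup a,\tup x^t)$ converges to that of $(\tup a,\tup x)$, and $\tup x^t\to0$ weakly. Choosing $t_1,\dots,t_L$ successively gives the required copies. Hence $\cM\subseteq\cM^{\cV}$ is algebraically closed. By (H2), $\cP_i\cap\cM=\cB_i$, so Proposition \ref{prop:closed} and Lemma \ref{lem:freeness} apply.

For the algebras $\cB_i^{\cV}$, the first identity in \eqref{eq:tree} is clear. The second is Theorem \ref{thm:mixing} with $\cN=\cM$. We apply Lemma \ref{lem:freeness} again.
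\end{proof}

For the corollary in the introduction, let $\cP$ be the Pinsker algebra of $\cB$ in $L(F_r)^{\cV}$. It contains the commutants by (H4), so we only need $\cB^{\cV}\subseteq\cP$. We may assume that $\cV$ is countably incomplete, since otherwise $\cB^{\cV}=\cB$. As $\cB$ is diffuse and hyperfinite, for each $x\in\cB^{\cV}$ there is a Haar unitary in $\cB^{\cV}$ commuting with both $\cB$ and $x$. Two applications of (H4) give $x\in\cP$.

\begin{rem}[Amalgamated free products]\label{rem:amalgam}
In a Connes-embeddable free product, the commutants of all Haar unitaries of one factor generate an algebra that is free from the other factor \cite{JKE}. This fails with amalgamation over the hyperfinite factor $\cR$. Let $F_2=\ip{a,b}$ and $\cM=\cR\mathbin{\overline\otimes}L(F_2)=\cM_1*_{\cR}\cM_2$, and let $z\in\cR$ be a Haar unitary. All nonzero powers of $1\otimes a$ and $z\otimes a$ are orthogonal to $\cR$. Now $\cM_1=L^\infty(\mathbb T,\cR)$, and $z$ is approximately conjugate to $\lambda z$ for each $\lambda\in\mathbb T$. So there is a unitary $w\in\cM_1^{\cU}$ with $w(z\otimes1)w^*=z\otimes a$. Then $w$ commutes with $1\otimes a$, and $w(1\otimes b)w^*$ commutes with $z\otimes a$. These two commutants therefore generate an algebra containing $1\otimes b$.
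\end{rem}

\section{Free independence phenomena in matrix ultraproducts}\label{sec:matrix}

We return to the random inclusion $\cM\subseteq\cQ$. After passing to Gaussian generators, we prove algebraic closedness and then weak coarseness. The latter identifies the intersections $\cP_i\cap\cM$.

\subsection{The Gaussian model}

Write $U_j^{(n)}=V\Delta V^*$, where $\Delta$ is diagonal with increasing arguments in $[0,2\pi)$. Multiplying $V$ on the right by an independent uniform diagonal unitary makes it Haar distributed and independent of $\Delta$. Let $\Delta'$ be the diagonal matrix of increasing eigenvalues of an independent GUE matrix, and put $X_j^{(n)}=V\Delta'V^*$. The $X_j^{(n)}$ are independent GUE matrices, and almost surely $s_j=[X_j^{(n)}]_n$ is a free semicircular system.

Let $f(t)=\exp(2\pi i\,\sigma((-\infty,t]))$, where $\sigma$ is the semicircle law. Convergence of the empirical spectral distributions gives $\norm{\Delta-f(\Delta')}_2\to0$ almost surely. Hence $u_j=f(s_j)$. Since $f$ is continuous and is injective on $(-2,2)$, we have
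\[
\cM=\Ws(s_1,s_2,\dots)\quad\text{and}\quad u_j\in\mathrm C^*(s_j).
\]
Our conclusions concern only the $U_j^{(n)}$, so by Fubini's theorem we may use such auxiliary randomness.

We use Gaussian concentration (see \cite[Chapter 2]{AGZ}). If $\psi$ is a real function of finitely many independent GUE or Ginibre matrices and is $\Lambda$-Lipschitz for $\norm{\cdot}_2$, then
\begin{equation}\label{eq:conc}
\bP(|\psi-\bE\psi|\ge t)\le2e^{-n^2t^2/2\Lambda^2}.
\end{equation}
For finite $m\le r$, write $\tup X^{(n)}=(X_j^{(n)})_{j\le m}$ and $\tup s=(s_j)_{j\le m}$. The Borel--Cantelli lemma has two consequences.
\begin{enumerate}[(C1)]
\item If the $\psi_n$ are uniformly Lipschitz, then $\psi_n(\tup X^{(n)})-\bE\psi_n\to0$ almost surely.
\item Suppose $\bP(\tup X^{(n)}\in\Omega_n)\ge2/3$ for large $n$. Then almost surely there are $\widetilde{\tup X}^{(n)}\in\Omega_n$, for large $n$, with operator norms at most $3$ and $\norm{\widetilde{\tup X}^{(n)}-\tup X^{(n)}}_2\to0$.
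\end{enumerate}
For (C2), apply \eqref{eq:conc} to the distance from $\Omega_n\cap\{\max_j\norm{X_j}\le3\}$. Note that $\widetilde{\tup X}^{(n)}$ also represents $\tup s$, for every $\cU$. We invoke (C1) and (C2) for only countably many sequences, none depending on $\cU$. This produces a single almost sure event.

Let $\overline X$ be the $\norm{\cdot}_2$-nearest point to $X$ in the operator norm ball of radius $3$. This map is $1$-Lipschitz and commutes with adjoints and unitary conjugation. A \emph{test function} is a finite sum
\[
\phi(\tup X,\tup Y)=\sum_p|\tr_n p(\overline{\tup X},\tup Y)|,
\]
where the $p$ are $*$-polynomials over $\mathbb Q[i]$ and $\tup Y$ is a finite tuple of contractions. There are countably many test functions. Each is Lipschitz in $\tup X$, uniformly in $n$ and $\tup Y$. Given contractions $\tup x$ in $\cQ$, a neighborhood $\cO$ of the law of $(\tup s,\tup x)$, and $\eta>0$, there is a test function such that
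\begin{equation}\label{eq:test}
\phi(\tup s,\tup x)<\eta,\qquad\phi(\tup X,\tup Y)<1\implies\text{the law of }(\overline{\tup X},\tup Y)\text{ is in }\cO.
\end{equation}
Indeed, take large multiples of $w-\lambda_w$ for finitely many monomials $w$, where $\lambda_w\in\mathbb Q[i]$ is very close to $\tau(w(\tup s,\tup x))$.

\subsection{Algebraic closedness via invariant theory}

Equip $M_n(\bC)\otimes M_n(\bC)$ with its normalized trace, and let $\Sigma$ be the flip unitary. Thus
\begin{equation}\label{eq:flip}
(\tr_n\otimes\tr_n)(\Sigma(A\otimes B))=n^{-1}\tr_n(AB).
\end{equation}
For a self-adjoint $m$-tuple $\tup X$, let $V_D(\tup X)$ be the span of the vectors
\begin{equation}\label{eq:span}
p(\tup X)\otimes q(\tup X)\quad\text{and}\quad\Sigma\,(p(\tup X)\otimes q(\tup X)),
\end{equation}
where $p,q$ are monomials of degree at most $D$.

\begin{lem}\label{lem:hermite}
Let $T$ be a bounded map from self-adjoint $m$-tuples to $M_n(\bC)\otimes M_n(\bC)$. Suppose that $T(V\tup XV^*)=(V\otimes V)T(\tup X)(V\otimes V)^*$ for $V\in\bU_n$, and that
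\[
\norm{T(\tup X)-T(\tup X')}_2^2\le\Lambda\norm{\tup X-\tup X'}_2.
\]
For each $D\ge1$ there is a polynomial map $T_D$ with $T_D(\tup X)\in V_D(\tup X)$ for all $\tup X$ and
\[
\bE\norm{T(\tup X^{(n)})-T_D(\tup X^{(n)})}_2^2\le2\Lambda\sqrt{m/D}.
\]
\end{lem}

\begin{proof}
Let $T=\sum_{k\ge0}T^{[k]}$ be the Hermite expansion for the GUE measure, and put $T_D=\sum_{k\le D}T^{[k]}$. Let $\tup X,\tup X'$ be independent GUE tuples, and put $\tup X_t=e^{-t}\tup X+\sqrt{1-e^{-2t}}\,\tup X'$. Mehler's formula gives
\[
2\sum_k(1-e^{-kt})\,\bE\norm{T^{[k]}(\tup X)}_2^2=\bE\norm{T(\tup X)-T(\tup X_t)}_2^2\le\Lambda\sqrt{2mt}.
\]
Taking $t=1/D$ proves the estimate.

The Hermite projections commute with the action of $\bU_n$, so $T_D$ is equivariant. Hence $(\Tr\otimes\Tr)(T_D(\tup X)(A\otimes B))$ is a conjugation-invariant polynomial in $(\tup X,A,B)$. By the first fundamental theorem of matrix invariants \cite{Pro}, it is a linear combination of products of traces of words. It is bilinear in $(A,B)$ and has degree at most $D$ in $\tup X$. So each term is a scalar function of $\tup X$ times $\Tr(p(\tup X)A)\Tr(q(\tup X)B)$ or $\Tr(p(\tup X)Aq(\tup X)B)$, with $\deg p,\deg q\le D$. These two forms correspond to the two kinds of vectors in \eqref{eq:span}.
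\end{proof}

We apply the lemma to the barycenter of a measure on approximate copies of $\tup x$, chosen to make the overlap between two samples as small as possible.

\begin{proof}[Proof of Theorem \ref{thm:embedding}(1)]
Fix data as in Definition \ref{def:closed}, with $\tup x$ a $d$-tuple. Approximating $\tup a$ by polynomials, we may replace it by $\tup s=(s_1,\dots,s_m)$ for some $m$. Choose $\eta$ with $2L^2\eta<\min(1,\epsilon^2)$. Choose $\phi$ as in \eqref{eq:test}, and let $\Lambda$ be its Lipschitz constant in $\tup X$.

For a $d$-tuple $\tup Y$ of contractions, put $R(\tup Y)=\sum_jY_j\otimes Y_j^*$. Then $\norm{R(\tup Y)}_2\le d$ and
\begin{equation}\label{eq:overlap}
\ip{R(\tup Y),R(\tup Y')}=\sum_{j,j'}|\ip{Y_j,Y'_{j'}}|^2.
\end{equation}
For a probability measure $\mu$ on the compact set of such tuples, define
\[
R_\mu=\int R\,d\mu,\qquad J_{\tup X}(\mu)=\norm{R_\mu}_2^2+\int\phi(\tup X,\cdot)\,d\mu.
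\]
A minimizer $\mu$ of $J_{\tup X}$ exists by compactness. Differentiating toward any other $\nu$ gives
\begin{equation}\label{eq:variation}
2\ip{R_\mu,R_\nu-R_\mu}+\int\phi(\tup X,\cdot)\,d(\nu-\mu)\ge0.
\end{equation}
If $\mu'$ minimizes $J_{\tup X'}$, then adding the two instances of \eqref{eq:variation} yields
\[
\norm{R_\mu-R_{\mu'}}_2^2\le\Lambda\norm{\tup X-\tup X'}_2.
\]
So $T(\tup X)=R_\mu$ does not depend on the minimizer. It is therefore equivariant, and it satisfies the hypotheses of Lemma \ref{lem:hermite}. Taking $\nu$ to be a point mass in \eqref{eq:variation} gives
\begin{equation}\label{eq:minJ}
\min J_{\tup X}\le\phi(\tup X,\tup Y)+2\ip{T(\tup X),R(\tup Y)}\qquad\text{for every }\tup Y.
\end{equation}

Put $\delta^2=6\Lambda\sqrt{m/D}$, with $D$ so large that $2d\delta<\eta$. By Markov's inequality and (C2), we can represent $\tup s$ by bounded tuples $\widetilde{\tup X}^{(n)}$ at which $\norm{T-T_D}_2\le\delta$. The sets used in (C2) depend only on $\phi$ and $D$. Represent $\tup x$ by contractions $\tup Y^{(n)}$.

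Consider the vectors \eqref{eq:span} at $\widetilde{\tup X}^{(n)}$. By \eqref{eq:flip}, their Gram matrix converges to the direct sum of two copies of the Gram matrix of the $p(\tup s)\otimes q(\tup s)$. The limit is invertible, since monomials in a free semicircular system are linearly independent. The inner products of $R(\tup Y^{(n)})$ with these vectors tend to zero along $\cU$. For the first kind this is because $\tup x\perp\cM$, and for the second it follows from \eqref{eq:flip}. Hence the projection of $R(\tup Y^{(n)})$ onto $V_D(\widetilde{\tup X}^{(n)})$ tends to zero. By \eqref{eq:minJ},
\[
\lim_{n\to\cU}\min J_{\widetilde{\tup X}^{(n)}}\le\phi(\tup s,\tup x)+2d\delta<2\eta.
\]

Finally, sample $\tup Y^1,\dots,\tup Y^L$ independently from a minimizer. For $\cU$-most $n$, the expectation of
\[
\sum_l\phi(\widetilde{\tup X}^{(n)},\tup Y^l)+\sum_{l\ne l'}\ip{R(\tup Y^l),R(\tup Y^{l'})}
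\]
is less than $2L^2\eta$, so some sample satisfies this bound. By \eqref{eq:test} and \eqref{eq:overlap}, these samples define the required tuples in $\cQ$.
\end{proof}

\subsection{Weak coarseness}

Let $\beta=\sum_jp_j\otimes q_j^{\op}$ be a finite sum, with $p_j,q_j$ polynomials in $m$ variables. Write $\beta_{\tup X}$ for the operator $\xi\mapsto\sum_jp_j(\tup X)\xi q_j(\tup X)$, and put $\norm{\beta}_{\min}=\norm{\sum_jp_j(\tup s)\otimes q_j(\tup s)^{\op}}_{\min}$.

\begin{lem}[Boundedly many outliers]\label{lem:outliers}
Let $H_n=\beta_{\tup X^{(n)}}^*\beta_{\tup X^{(n)}}$, acting on $L^2(M_n(\bC))$, and let $\lambda>\norm{\beta}_{\min}^2$. The expected number of eigenvalues of $H_n$ in $[\lambda,\infty)$, counted with multiplicity, is bounded in $n$.
\end{lem}

\begin{proof}
Let $d\ge1$ bound the total degree of $\beta^*\beta$. By concentration, the $L^p$ norms of the random variables $\norm{X_j^{(n)}}$ are bounded uniformly for $p\le n$. So there is $K\ge\lambda$ such that
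\begin{equation}\label{eq:moment}
\bE(2\norm{H_n}/K)^q\le2^{-q}\qquad\text{whenever }dq\le n.
\end{equation}
Let $P_q(t)$ be the $q$th Chebyshev polynomial evaluated at $t/K$. Then $|P_q(t)|\le\max(1,(2|t|/K)^q)$.

The trace of the operator $\xi\mapsto A\xi B$ is $n^2\tr_n(A)\tr_n(B)$. The genus expansion for products of two GUE traces (see \cite[Chapters 1 and 5]{MS}) therefore gives
\[
n^{-2}\,\bE\Tr P_q(H_n)=\Phi_q(n^{-2}),
\]
where $\Phi_q$ is a real polynomial of degree at most $D=dq$. Moreover, $\Phi_q(0)=(\tau\otimes\tau)(P_q(\beta^*\beta))$, with $\beta$ evaluated at $\tup s$. By \eqref{eq:moment}, $|\Phi_q(n^{-2})|\le2$ for $n\ge D$.

Let $q\ge1$, put $n_0=4D^2$, and take supremum norms on $[0,n_0^{-2}]$. Markov's inequality for polynomials gives $\norm{\Phi_q'}\le2D^2n_0^2\norm{\Phi_q}$. Each point of the interval is within $n_0^{-3}$ of some $n^{-2}$ with $n\ge n_0$. Thus $\norm{\Phi_q}\le2+\frac12\norm{\Phi_q}$, so $\norm{\Phi_q}\le4$ and
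\begin{equation}\label{eq:firstorder}
n^2|\Phi_q(n^{-2})-\Phi_q(0)|\le128(dq)^6\qquad\text{for }n\ge4(dq)^2.
\end{equation}

Choose a smooth $\chi:\mathbb R\to[0,1]$ that vanishes on $(-\infty,\norm{\beta}_{\min}^2]$ and equals $1$ on $[\lambda,\infty)$. On $[-K,K]$ we have $\chi=\sum_qa_qP_q$, where $a_q$ decays faster than any power of $q$. Put $N=\lfloor\sqrt n/(2d)\rfloor$ and $\chi_N=\sum_{q\le N}a_qP_q$. Then $\chi-\chi_N=O(n^{-2})$ on $[-K,K]$. In particular, $\sum_{q\le N}a_q\Phi_q(0)=O(n^{-2})$. For all real $t$,
\[
\chi(t)\le\chi_N(t)+O(n^{-2})+C(2|t|/K)^N,\qquad C=1+\sum_q|a_q|.
\]
Combining this with \eqref{eq:moment} and \eqref{eq:firstorder}, we obtain
\[
\bE\Tr\chi(H_n)\le128d^6\sum_q|a_q|q^6+O(1)+Cn^22^{-N}=O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}(2)]
Let $\beta$ have coefficients in $\mathbb Q[i]$, and let $\lambda>\norm{\beta}_{\min}^2$ be rational. By Lemma \ref{lem:outliers} and (C2), there are $L\in\bN$ and bounded representatives $\widetilde{\tup X}^{(n)}$ of $\tup s$ for which $\beta_{\widetilde{\tup X}^{(n)}}^*\beta_{\widetilde{\tup X}^{(n)}}$ has fewer than $L$ eigenvalues in $[\lambda,\infty)$.

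Suppose that $x\in\cQ\ominus\cM$ satisfies $\norm{\beta_{\tup s}x}_2^2>\lambda\norm{x}_2^2$. Note that $\beta_{\tup s}x\in\cQ\ominus\cM$. After rescaling, apply algebraic closedness to the pair $(x,\beta_{\tup s}x)$. We obtain $x^1,\dots,x^L\in\cQ$ such that the Gram matrices of $(x^l)_l$ and $(\beta_{\tup s}x^l)_l$ are as close as we like to $\norm{x}_2^2I_L$ and $\norm{\beta_{\tup s}x}_2^2I_L$. Lift the $x^l$ to matrices. For $\cU$-most $n$, they span an $L$-dimensional space on which $\norm{\beta_{\widetilde{\tup X}^{(n)}}\xi}_2^2\ge\lambda\norm{\xi}_2^2$. This contradicts the min-max principle.

By norm continuity, \eqref{eq:coarse} holds for coefficients in $\mathrm C^*(s_1,s_2,\dots)$, and hence for coefficients in the group algebra $\bC F_r$. By \cite{DH}, there are finitely supported Fourier multipliers $m_k:\cM\to\bC F_r$ with $\norm{m_k}_{\mathrm{cb}}\le1$ that converge to the identity pointwise in $\norm{\cdot}_2$. Apply \eqref{eq:coarse} to $m_k(a_j)$ and $m_k(b_j)$, and let $k\to\infty$.
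\end{proof}

\subsection{Proof of freeness of Pinsker algebras}

The next lemma follows Hayes' approach to the Peterson--Thom conjecture \cite{Hay22}, including the concentration argument of \cite{HJNS}. That weak coarseness suffices for the Peterson--Thom property was observed in \cite{HJK26}. We give the proof because our hypothesis concerns entropy in the presence of $\cQ$ rather than $\cM$.

\begin{lem}\label{lem:amenable}
Almost surely, for every $\cU$, every $\cA\subseteq\cM$ with $h(\cA:\cQ)=0$ is amenable.
\end{lem}

\begin{proof}
Take an independent copy $(X_j'^{(n)})_j$ of the GUE family, and let $\pi:\cM\to\cQ$ be the embedding it defines. Theorem \ref{thm:embedding}(2) applies to the doubled family, which generates $\cM*\pi(\cM)$. Moreover, $L^2(\cM*\pi(\cM))$ is a multiple of the coarse $\cM$-$\pi(\cM)$ bimodule. Hence, for all $\xi\in\cQ$ and $a_j,b_j\in\cM$,
\begin{equation}\label{eq:double}
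\Big\|\sum_ja_j\xi\pi(b_j)\Big\|_2\le\Big\|\sum_ja_j\otimes b_j^{\op}\Big\|_{\min}\norm{\xi}_2.
\end{equation}

Let $\tup a$ be a finite tuple of contractions in $\cA$, and let $\epsilon>0$. We claim that some unitary $v\in\cQ$ satisfies $\norm{\tup a-v\pi(\tup a)v^*}_2\le6\epsilon$. Choose a tuple $\tup p$ of polynomials over $\mathbb Q[i]$ with $\norm{\tup p(\tup s)-\tup a}_2<\epsilon$. The function
\[
\Delta_n(\tup X,\tup X')=\min_{V\in\bU_n}\norm{\tup p(\overline{\tup X})-V\tup p(\overline{\tup X'})V^*}_2
\]
is $\Lambda$-Lipschitz, with $\Lambda$ depending only on $\tup p$.

Fix $\eta>0$. Since $h(\cA:\cQ)=0$, there are $\tup z$ from $\cQ$ and a test function $\phi$ with $\phi(\tup s,\tup a,\tup z)<1/2$ and the following property. For large $n$, there is a family of at most $e^{\eta n^2}$ orbits such that $\phi(\tup X,\tup A,\tup Z)<1$ forces $\tup p(\overline{\tup X})$ to be within $2\epsilon$ of one of them. Put $\psi_n(\tup X)=\min_{\tup A,\tup Z}\phi(\tup X,\tup A,\tup Z)$. By (C1), $\bE\psi_n<1/2$ for $\cU$-most $n$, and then $\bP(\psi_n<1)\ge1/2$. So some fixed orbit is within $2\epsilon$ of $\tup p(\overline{\tup X})$ with probability at least $\frac12e^{-\eta n^2}$. By independence,
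\[
\bP(\Delta_n\le4\epsilon)\ge\tfrac14e^{-2\eta n^2}.
\]
Comparing with \eqref{eq:conc} gives $\lim_{n\to\cU}\bE\Delta_n\le4\epsilon+2\Lambda\sqrt\eta$. Let $\eta\to0$ and apply (C1) to $\Delta_n$. This proves the claim.

Now take $\xi=v$ in \eqref{eq:double}, pair with $v$, and let $\epsilon\to0$. We find that
\[
\Big|\sum_j\tau(a_jb_j)\Big|\le\Big\|\sum_ja_j\otimes b_j^{\op}\Big\|_{\min}\qquad(a_j,b_j\in\cA).
\]
By \cite[Theorem 6.2.7]{BO}, $\tau$ extends to an $\cA$-central state on $B(L^2(\cA))$. Thus $\cA$ is amenable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:amenable}, $\cP_i\cap\cM$ is amenable. It contains $\cB_i$, so it equals $\cB_i$. Statements (1)--(3) now follow from Theorem \ref{thm:embedding}(1), Proposition \ref{prop:closed}, and Lemma \ref{lem:freeness}. Finally, let $\cP$ be any Pinsker algebra of $\cQ$ with $\cP\cap\cM$ diffuse. This intersection is amenable, so it lies in a maximal amenable $\cB\subseteq\cM$. By (H3) and (H4), $\cP$ is the Pinsker algebra of $\cB$.
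\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:words}]
Assume (1). The algebras $\cB_j=L(\ip{v_j})$ are free. Each is maximal amenable, since an infinite maximal amenable subgroup of a hyperbolic group generates a maximal amenable subalgebra \cite{BC}. (For $r=\infty$, combine this with amenable absorption for the free factors $L(F_m)\subseteq L(F_\infty)$ \cite[Theorem A]{HJNS}.) For every $\cU$, the element $[B_j^{(n)}]_n$ commutes with the diffuse algebra $L(\ip{w_j})$, so it lies in $\cP_j$ by (H4). By Theorem \ref{thm:main}(3), all alternating centered $*$-moments tend to zero along every $\cU$. Hence they tend to zero, which is (2).

Conversely, apply (2) to $B_j^{(n)}=v_j(\tup U^{(n)})$. It shows that the $v_j$ are free Haar unitaries in $L(F_r)$, which is (1).
\end{proof}

\section{Failure of existentiality}\label{sec:existential}

We construct a polynomial optimization problem whose value in $\cQ$ exceeds its value in $\cM$. Elements of $\cM$ are approximated by Lipschitz functions of the random matrices, and we show that such functions cannot find the optimum.

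\subsection{A spin glass on the unitary group}

Call $A,B\in\bU_n$ \emph{expanding} if
\[
\norm{[A,\xi]}_2^2+\norm{[B,\xi]}_2^2\ge\tfrac12\norm{\xi-\tr_n(\xi)}_2^2\qquad(\xi\in M_n(\bC)).
\]
For two independent Haar random unitaries, the best constant converges almost surely to $4-2\sqrt3>1/2$ \cite{Has,BoCo2}. So they are almost surely expanding for large $n$.

Fix an expanding pair and $L\in\bN$. For $Y\in\bU_n$, consider the twelve letters consisting of $A^{\pm1},B^{\pm1},Y^{\pm1}$ and six copies of $1$. Let $w(Y)$ run over the $12^L$ strings of $L$ letters, evaluated as products. For a tuple $\tup G=(G_w)_w$ of independent Ginibre matrices, put
\[
F(Y)=12^{-L/2}(w(Y))_w,\qquad H_{\tup G}(Y)=\re\ip{\tup G,F(Y)}.
\]
Then $\norm{F(Y)}_2=1$, and $H_{\tup G}$ is a centered Gaussian process with covariance $\re\ip{F(Y),F(Y')}/(2n^2)$.

\begin{lem}\label{lem:kernel}
The kernel $\kappa(Y,Y')=\ip{F(Y),F(Y')}$ is real, and
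\[
0\le\kappa(Y,Y')\le e^{-L\norm{Y-Y'}_2^2/408},\qquad\norm{F(Y)-F(Y')}_2\le\sqrt L\,\norm{Y-Y'}_2.
\]
\end{lem}

\begin{proof}
Let $\Theta\xi=\frac1{12}\sum_\ell\ell(Y)\,\xi\,\ell(Y')^*$, where $\ell$ runs over the letters. Then $0\le\Theta\le1$ on $L^2(M_n(\bC))$, and $\kappa(Y,Y')=\ip{\Theta^L1,1}$. Moreover,
\[
12\ip{(1-\Theta)\xi,\xi}=\norm{[A,\xi]}_2^2+\norm{[B,\xi]}_2^2+\norm{Y\xi-\xi Y'}_2^2.
\]
Since $1-\Theta^L\le L(1-\Theta)$, we get $1-\kappa(Y,Y')\le L\norm{Y-Y'}_2^2/12$. This gives the Lipschitz bound.

Let $\xi$ be a unit vector, and put $\xi_0=\xi-\tr_n(\xi)$. Since $1-|\tr_n(\xi)|\le\norm{\xi_0}_2$, we have $\norm{Y-Y'}_2\le\norm{Y\xi-\xi Y'}_2+4\norm{\xi_0}_2$. By Cauchy--Schwarz and expansion,
\[
\norm{Y-Y'}_2^2\le17\big(\norm{Y\xi-\xi Y'}_2^2+\norm{\xi_0}_2^2\big)\le408\ip{(1-\Theta)\xi,\xi}.
\]
Thus $\norm{\Theta}\le1-\norm{Y-Y'}_2^2/408$, which gives the bound on $\kappa$.
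\end{proof}

We use the inequalities of Sudakov and Dudley \cite[Theorems 3.18 and 11.17]{LT}. For a centered Gaussian process $Z$ with covering numbers $N(t)$ in its $L^2$ metric, they say that
\[
c\sup_{t>0}t\sqrt{\log N(t)}\le\bE\sup Z\le C\int_0^\infty\sqrt{\log N(t)}\,dt.
\]
In the rest of this section, $c$ and $C$ are positive absolute constants that may change from line to line.

\begin{prop}\label{prop:gap}
Let $L$ be sufficiently large.
\begin{enumerate}
\item For large $n$, we have $\bE\max_{Y\in\bU_n}H_{\tup G}(Y)\ge c\sqrt{\log L}$.
\item If $\cY:M_n(\bC)^{12^L}\to\bU_n$ is $\Lambda$-Lipschitz for $\norm{\cdot}_2$, then
\[
\bE H_{\tup G}(\cY(\tup G))\le C\sqrt{\log\log L}+o(1)\qquad(n\to\infty),
\]
where the error term depends only on $L$, $\Lambda$, and $n$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For self-adjoint $X,X'$ of norm at most $3$, we have $\norm{e^{iX/3}-e^{iX'/3}}_2\ge\frac14\norm{X-X'}_2$. These matrices have GUE measure at least $1/2$ for large $n$. A $\norm{\cdot}_2$-ball of radius $t$ has GUE measure at most $(\sqrt e\,t)^{n^2}$. Hence $\bU_n$ contains a $\delta$-separated set with at least $\frac12(7\delta)^{-n^2}$ elements. Take $\delta=L^{-1/4}$. By Lemma \ref{lem:kernel}, the image of this set under $F$ is $1$-separated when $L$ is large. Sudakov's inequality gives (1).

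(2) Put $m=\lceil\log L\rceil$ and $\delta=m/\sqrt L$. For large $L$, Lemma \ref{lem:kernel} gives
\begin{equation}\label{eq:decor}
\norm{Y-Y'}_2\ge\delta/2\implies\kappa(Y,Y')\le1/m.
\end{equation}
Let $\tup G_0,\dots,\tup G_m$ be independent copies of $\tup G$. For $\rho\in[0,1]$ and $1\le i\le m$, put $\tup G^i=\sqrt\rho\,\tup G_0+\sqrt{1-\rho}\,\tup G_i$. The function
\[
D(\rho)=\bE\norm{\cY(\tup G^1)-\cY(\tup G^2)}_2
\]
is continuous, and $D(1)=0$. Fix the smallest $\rho$ with $D(\rho)\le\delta$. Then either $\rho=0$ or $D(\rho)=\delta$. Let
\[
S=\{\tup Y\in\bU_n^m:\norm{Y_i-Y_j}_2\le2\delta\text{ and }\rho\,\kappa(Y_i,Y_j)\le1/m\text{ for all }i\ne j\}.
\]
By \eqref{eq:conc} and \eqref{eq:decor}, the tuple $(\cY(\tup G^i))_i$ lies in $S$ with probability $1-o(1)$.

Consider the Gaussian process $\cH(\tup Y)=\frac1m\sum_iH_{\tup G^i}(Y_i)$. On $S$, its variance is
\[
\frac1{2n^2m^2}\Big(m+\sum_{i\ne j}\rho\,\kappa(Y_i,Y_j)\Big)\le\frac1{n^2m}.
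\]
Let $d$ be $n$ times the $L^2$ metric of this process. Then $S$ has $d$-diameter at most $2/\sqrt m$. By Lemma \ref{lem:kernel}, $d(\tup Y,\tup Y')\le\sqrt L\max_i\norm{Y_i-Y_i'}_2$.

Let $0<t\le1$. By volume comparison in dimension $2n^2$, the possible $Y_1$ are covered by $(3\sqrt L/t)^{2n^2}$ balls of radius $t/\sqrt L$. Given such a ball, each remaining $Y_i$ is within $3m/\sqrt L$ of its center. So the possible $Y_i$ are covered by $(7m/t)^{2n^2}$ balls of radius $t/\sqrt L$. Since $\log L\le m$, the set $S$ is covered by $\exp(Cn^2m\log(7m/t))$ sets of $d$-diameter at most $2t$. Dudley's inequality and the variance bound give
\[
\bE\sup_S|\cH|\le\frac1n+C\int_0^{2/\sqrt m}\sqrt{m\log(7m/t)}\,dt\le C\sqrt{\log m}.
\]

Finally, $\bE H_{\tup G}(\cY(\tup G))=\bE\,\cH((\cY(\tup G^i))_i)$. The event that this tuple is outside $S$ contributes $o(1)$ by Cauchy--Schwarz, because $|H_{\tup G}|\le\norm{\tup G}_2$ and $\bE\norm{\tup G}_2^2=12^L$.
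\end{proof}

\subsection{Proof of non-existentiality}

It remains to find enough independent Ginibre matrices when $r$ is small. We do this in a corner of $\cM$.

\begin{proof}[Proof of Theorem \ref{thm:embedding}(3)]
With the constants of Proposition \ref{prop:gap}, fix $L$ such that $C\sqrt{\log\log L}<c\sqrt{\log L}$. Fix $k$ with $\binom{k-1}2\ge12^L+2$, and put $n'=\lfloor n/k\rfloor$.

Conjugating all the $X_j^{(n)}$ by a common random unitary does not change the isomorphism class of $\cM\subseteq\cQ$. Neither does deleting boundedly many rows and columns. First diagonalize $X_1^{(n)}$, with increasing eigenvalues. Delete the last $n-kn'$ rows and columns, and divide every matrix into $k^2$ blocks of size $n'$. Then conjugate by a block diagonal unitary, determined by the first block row of $X_2^{(n)}$, so that the blocks $(1,j)$ of $X_2^{(n)}$ are positive for $j\ge2$.

The block matrix units $e_{ij}\in\cQ$ now lie in $\cM$. Indeed, $e_{jj}$ is a spectral projection of $s_1$. Also $e_{1j}$ is the polar part of $e_{11}s_2e_{jj}$, since the quarter-circle law has no atom at zero. Put $e=e_{11}$. Then $e\cQ e=\prod_{n\to\cU}M_{n'}(\bC)$, and $e\cM e$ is generated by the limits of all the blocks.

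The blocks $(i,j)$ of $X_2^{(n)}$ with $2\le i<j\le k$, multiplied by $\sqrt{n/n'}$, are still independent Ginibre matrices. They are independent of all other blocks except their adjoints. Let $A,B$ be the polar parts of two of them, and let $\tup G$ consist of $12^L$ others. Let $\tup Z$ list all blocks of all the $X_j^{(n)}$, except those used in $\tup G$ and their adjoints. Then $\tup G$ is independent of $(A,B,\tup Z)$. The matrices $A,B$ are independent Haar unitaries, so they are almost surely eventually expanding. Their limits lie in $e\cM e=\Ws(\tup g,\tup z)$, where $\tup g,\tup z$ are the limits of $\tup G,\tup Z$.

For a unitary $y=[Y^{(n)}]_n\in e\cQ e$, put $H(y)=\lim_{n\to\cU}H_{\tup G}(Y^{(n)})$. This is the real part of the trace of a fixed $*$-polynomial in $y$ with coefficients in $e\cM e$. We apply Proposition \ref{prop:gap} and \eqref{eq:conc} conditionally on $(A,B,\tup Z)$. The function $\tup G\mapsto\max_YH_{\tup G}(Y)$ is $1$-Lipschitz. So almost surely, for every $\cU$, some unitary $y_0\in e\cQ e$ satisfies
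\begin{equation}\label{eq:lower}
H(y_0)\ge c\sqrt{\log L}.
\end{equation}

For a self-adjoint $*$-polynomial $p$ over $\mathbb Q[i]$, put $\cY(\tup G)=\exp(ip(\overline{\tup G},\overline{\tup Z}))$. Both $\cY$ and $\tup G\mapsto H_{\overline{\tup G}}(\cY(\tup G))$ are Lipschitz, uniformly in $n$, $A$, $B$, and $\tup Z$. Also $\bE\norm{\tup G-\overline{\tup G}}_2\to0$. So almost surely, for every $\cU$ and every such $p$, the unitary $y=\exp(ip(\tup g,\tup z))$ satisfies
\begin{equation}\label{eq:upper}
H(y)\le C\sqrt{\log\log L}.
\end{equation}
These unitaries are $\norm{\cdot}_2$-dense in the unitary group of $e\cM e$, so \eqref{eq:upper} holds on that whole group.

If $\cM\subseteq\cQ$ were existential, then $\Ws(\cM,y_0)$ would embed over $\cM$ into an ultrapower of $\cM$. The image of $y_0$ would lift to a family of unitaries in $e\cM e$. Then \eqref{eq:upper} would hold for $y_0$, contradicting \eqref{eq:lower}.
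\end{proof}

\end{document}
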